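\documentclass[a4paper,11pt]{article}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essosc}{ess\,osc}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Continuity of solutions to porous media equations\\ with nonlinear gradient noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that bounded solutions of stochastic porous media and fast diffusion equations with nonlinear, space dependent, conservative Brownian noise are almost surely continuous, for every exponent $m\in(0,\infty)$. For $m\le3$ they are H\"older continuous, with a deterministic exponent. The proof is pathwise, and covers rough signals that have diffusive size on average over the dyadic scales. Two examples show the limits of the pathwise result. A signal with a better modulus of continuity than Brownian motion can create a shock, and for $m>3$ H\"older continuity can fail.
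\end{abstract}

\section{Introduction}

This paper concerns the pointwise regularity of solutions to
\begin{equation}\label{eq}
\partial_tu=\nabla\cdot\big(\ab(t,x)\nabla u^{[m]}\big)+\nabla\cdot\big(A(x,u)\circ dz_t\big)\qquad\text{in }(0,T)\times Q,
\end{equation}
where $u^{[m]}=|u|^{m-1}u$ with $m\in(0,\infty)$, the set $Q\subseteq\R^d$ is open, and $z$ is an $n$-dimensional Brownian motion or a more general rough path. The choice $\ab=\mathrm I$ gives the stochastic porous media and fast diffusion equations. When $m\ge1$ we allow any measurable, uniformly elliptic matrix $\ab$.

We show that bounded solutions are continuous for every $m$, and H\"older continuous for $m\le3$, if the signal satisfies a scale invariant condition (cf.\ Theorem \ref{thm:path}). Brownian paths satisfy this condition almost surely (cf.\ Theorem \ref{thm:BM}). The result applies to the solutions of the periodic and Dirichlet problems with bounded initial data (cf.\ Theorem \ref{thm:bdd}). We also show that neither the condition on the signal nor the restriction $m\le3$ can be dropped (cf.\ Theorem \ref{thm:ex}).

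Equations like \eqref{eq} describe fluctuations of particle systems around their hydrodynamic limits, and mean field systems with common noise. For $m=1$ they include the Dean--Kawasaki equation with correlated noise and a smoothed square root. See \cite{FG19,FG24} for these applications. The noise term on its own is a nonlinear conservation law, and it produces shocks. Since Brownian increments are of order $\sqrt{t}$, this term has the same scaling as the diffusion, and there is no small parameter which decides between the two.

We take our tools from Clini's treatment of the Dirichlet problem \cite{Cli23}, which builds on Fehrman and Gess \cite{FG19} and on Lions, Perthame and Souganidis \cite{LPS13}. In these works the kinetic equation \cite{CP03} is tested against functions carried by the rough characteristics, which removes the noise. In \cite{Cli23,FG19} the resulting distortion of the test functions is kept small by restarting the characteristics on a fine time grid, and the outcome is an $L^1$-contraction. Here we use the same device to prove local energy estimates.

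The main obstacle is that different values of $u$ travel with different velocities $\partial_\xi A(x,\xi)\dot z$. No change of the space variable removes the noise. A transported cutoff function therefore depends on $\xi$, and it produces an error which is quadratic in $\nabla u$, like the dissipation itself. A second obstacle is that Brownian motion exceeds every fixed multiple of $\sqrt t$ on infinitely many scales.

Without noise, continuity and H\"older continuity are classical \cite{CF79,DF85,DiB93}. For uniformly parabolic stochastic equations whose noise does not involve $\nabla u$, H\"older estimates are proved in \cite{DMH15,HWW17}. With gradient noise, Dareiotis and Gerencs\'er \cite{DGer17} proved a weak Harnack inequality and almost sure continuity at each fixed point, with a null set depending on the point. Agresti, Sauerbrey and Veraar \cite{ASV25} obtained H\"older continuity for uniformly parabolic equations with linear, spatially smooth transport noise, by removing the noise with a stochastic flow. In \eqref{eq} the transport coefficient $\partial_\xi A(x,u)$ is only as regular as the unknown, so this method is not available.

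For degenerate equations, the literature provides well-posedness \cite{GS17,FG19,DG20,Cli23,FG24}, supremum bounds \cite{DG19}, fractional Sobolev regularity \cite{GS17,FG19}, and results on the propagation of the support \cite{SU26}. In one dimension, for a quadratic flux independent of $x$, Gassiat and Gess \cite{GG19} proved Lipschitz bounds which degenerate on a random set of times. To our knowledge, the continuity of the sample paths of \eqref{eq} was open for general nonlinear $A$, even for $m=1$ and $\ab=\mathrm I$.

Our results are interior results. We do not treat regularity at $\partial Q$ or unregularized square root coefficients. For $m>3$ and Brownian noise we prove continuity, but we do not decide whether H\"older continuity fails.

\subsection{Structure of the paper}
Section \ref{sec:main} contains the hypotheses and the results. In Section \ref{sec:def} we define local solutions and describe their rescalings. Continuity is proved in Section \ref{sec:cont}, and boundedness in Section \ref{sec:bdd}. The examples are constructed in Section \ref{sec:ex}. Appendix \ref{sec:app} collects the facts needed about the characteristics and about Brownian paths.

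\subsection{Overview of the methods}
We look at the solution in cylinders that move with one of the characteristic velocities, and whose shape is adapted to the size of $u$. Call a time scale $h$ good if the signal has size at most $K\sqrt h$ on it. We prove that the oscillation of $u$ drops by a fixed factor at each good scale. At the other scales we only use that it cannot increase. For Brownian motion and $K$ large, at least half of the dyadic scales are good, simultaneously at all times.

The reduction of the oscillation rests on two estimates. The first is an energy inequality for test functions that increase in $\xi$. It is proved on time windows so short that this monotonicity survives the transport. The number of windows costs only a power of the localization length, which De Giorgi's iteration tolerates. The second is a logarithmic estimate along a single family of characteristics. Its error is bounded by the first estimate, and the invariance of the Lebesgue measure turns it into a propagation of level sets in time.

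Several ingredients are borrowed. The iteration, the logarithmic estimate and the intrinsic cylinders follow the deterministic theory of De Giorgi, Moser and DiBenedetto \cite{Mos64,LSU68,DiB93}. Moving frames and truncation above a barrier appear in \cite{CV10,CCV11}. Counting good scales uniformly in time is Krylov's idea \cite{Kry03}, used for boundary regularity there and in \cite{Ger19}. The iterated logarithm in our examples plays the role it has in Petrovskii's criterion \cite{Pet35}.

\section{Preliminaries and main results}\label{sec:main}

\subsection{Hypotheses and notations}
The matrix $\ab$ is measurable and satisfies, for some $\Lambda\ge1$,
\begin{equation}\label{hyp:a}
\ab\, p\cdot p\ge\Lambda^{-1}|p|^2\ \text{ for }p\in\R^d,\qquad|\ab|\le\Lambda,\qquad\text{and }\ab=\mathrm I\text{ if }m<1.
\end{equation}
The coefficient $A:\R^d\times\R\to\R^{d\times n}$ satisfies
\begin{equation}\label{hyp:A}
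D_xA,\ \partial_\xi A\in C_b^5(\R^d\times\R).
\end{equation}
The signal $z$ is an $\alpha$-H\"older geometric rough path on $[0,T]$, with $\alpha\in(\frac13,\frac12)$. These hypotheses hold throughout.

We write $z_{s,t}=z_t-z_s$, set $z_t=z_0$ for $t<0$, and denote by $[z]_{\alpha;I}$ the H\"older seminorm of the path on an interval $I$. The size of the signal at time $t$ and scale $h$, in diffusive units, is
\[
Z(t,h):=h^{\alpha-\frac12}\,[z]_{\alpha;[t-h,t]}.
\]
Our condition on the signal is that, for some $L\ge1$,
\begin{equation}\label{hyp:z}
\sup_{t\in[0,T]}\ \sum_{j=1}^kZ(t,2^{-j})\le Lk\qquad\text{for all sufficiently large }k.
\end{equation}
It holds for every $\frac12$-H\"older path. For H\"older continuity we also assume that, for some $N_A\ge0$,
\begin{equation}\label{hyp:H}
|\partial_\xi^2A(x,\xi)|\le N_A\,|\xi|^{(m-3)_+/2}\qquad\text{on }\R^d\times\R.
\end{equation}
This follows from \eqref{hyp:A} when $m\le3$. It holds for all $m$ when $A$ is affine in $\xi$.

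We use two standard facts \cite[Chapter I]{DiB93}. If $B$ is a ball, a smooth bounded domain or the torus, and $I$ is an interval, then
\begin{equation}\label{sob}
\int_I\!\int_B|F|^{2+\frac4d}\le C_B\Big(\esssup_I\int_BF^2\Big)^{\frac2d}\int_I\!\int_B\big(|\nabla F|^2+F^2\big).
\end{equation}
If $V_j\ge0$ and $b>1$, then
\begin{equation}\label{iter}
V_{j+1}\le C_*b^jV_j^{1+\frac2d}\ \text{ for all }j\ge0,\quad V_0\le C_*^{-\frac d2}b^{-\frac{d^2}4}\qquad\Longrightarrow\qquad V_j\to0.
\end{equation}

\subsection{Main results}
Local pathwise kinetic solutions are introduced in Definition \ref{def:sol}. The first result is deterministic.

\begin{theorem}\label{thm:path}
Let $m\in(0,\infty)$ and assume \eqref{hyp:z}. Every bounded local pathwise kinetic solution of \eqref{eq} has a representative which is continuous on $(0,T]\times Q$. If \eqref{hyp:H} holds, in particular if $m\le3$, this representative is locally H\"older continuous on $(0,T]\times Q$, with an exponent depending only on $d,m,\alpha,\Lambda,N_A$ and $L$.
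\end{theorem}

The next result is proved in Appendix \ref{sec:app}.

\begin{theorem}\label{thm:BM}
Let $z$ be the Stratonovich lift of an $n$-dimensional Brownian motion. There is a constant $L=L(n,\alpha)$ such that \eqref{hyp:z} holds almost surely. Hence, outside a single null set, the conclusions of Theorem \ref{thm:path} hold for all coefficients and all bounded solutions.
\end{theorem}

Neither the solution nor the matrix $\ab$ needs to be adapted. Boundedness is automatic for the two global problems studied so far in the pathwise setting.

\begin{theorem}\label{thm:bdd}
Let $m\in(0,\infty)$, $\ab=\mathrm I$ and $\nabla_x\cdot A(x,0)=0$. Let $u$ be a pathwise kinetic solution with initial datum $u_0\in L^\infty$, in one of the following settings:
\begin{itemize}
\item[(i)] on the torus, in the sense of \cite{FG19};
\item[(ii)] on a smooth bounded domain $Q$ with zero Dirichlet conditions, in the sense of \cite{Cli23}, where $\partial_\xi A$ and $D_x\partial_\xi A$ vanish on $\partial Q\times\R$.
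\end{itemize}
Then $u$ is a bounded local pathwise kinetic solution. In particular, for Brownian noise, $u$ is almost surely continuous in the interior at all positive times, and locally H\"older continuous there if $m\le3$.
\end{theorem}

Finally, we have two examples in one dimension.

\begin{theorem}\label{thm:ex}
Let $d=n=1$, $Q=\R$, $\ab=1$, and let $A=A(\xi)$ equal $\xi^2/2$ for $|\xi|\le1$. Let $T=T(m)$ be small.
\begin{itemize}
\item[(i)] For every $m\ge1$ there are a path with $|z_{s,t}|\le C\sqrt{|t-s|\log\log(1/|t-s|)}$ and a local pathwise kinetic solution with $|u|\le1$ which has no continuous extension to the point $(T,0)$.
\item[(ii)] For every $m>3$ and the $\frac12$-H\"older path $z_t=-(8m+4)\sqrt{T-t}$, there is a local pathwise kinetic solution with $|u|\le1$ which is not H\"older continuous near $(T,0)$, with any exponent.
\end{itemize}
\end{theorem}

The modulus in (i) is smaller than L\'evy's modulus $\sqrt{2h\log(1/h)}$. Continuity for Brownian noise therefore cannot be deduced from the modulus of continuity of the Brownian path.

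\section{Definition and rescaling of local pathwise kinetic solutions}\label{sec:def}

The characteristics of \eqref{eq} solve the rough differential equation
\[
dX_t=-\partial_\xi A(X_t,\Xi_t)\circ dz_t,\qquad d\,\Xi_t=\nabla_x\cdot A(X_t,\Xi_t)\circ dz_t.
\]
For $s\le t$, let $\Psi_{t,s}=(Y_{t,s},\Pi_{t,s})$ send the position of a characteristic at time $t$ to its position at time $s$. It is a diffeomorphism of $\R^{d+1}$ which preserves the Lebesgue measure, and it satisfies the estimates of Lemma \ref{lem:flow}.

Suppose that $u^{[(m+1)/2]}$ has a locally square integrable spatial gradient. Then the truncations of $u$ away from zero have one too. This defines $\nabla u$ on $\{u\ne0\}$, and we put $\nabla u=0$ on $\{u=0\}$. Let $f(t,x,\xi)=\mathbf 1_{\{\xi<u(t,x)\}}$. For $\varphi\in C^2_c(Q\times\R)$ consider
\begin{equation}\label{D}
\int_Qm|u|^{m-1}\,\ab\nabla u\cdot(\nabla_x\varphi)(x,u)\,dx
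\qquad\text{and}\qquad
-\int_{Q\times\R}m|\xi|^{m-1}f\,\Delta_x\varphi\,dx\,d\xi.
\end{equation}
We let $\D_t(\varphi)$ be the first expression if $m\ge1$, and the second if $m<1$. When $\ab=\mathrm I$, the two agree whenever the first converges absolutely. This follows from the chain rule away from $\xi=0$ and dominated convergence.

\begin{definition}\label{def:sol}
A function $u\in L^2_{\rm loc}((0,T)\times Q)$ is a \emph{local pathwise kinetic solution} of \eqref{eq} if the following hold.
\begin{itemize}
\item[(i)] The function $u^{[(m+1)/2]}$ and its spatial gradient belong to $L^2_{\rm loc}((0,T)\times Q)$.
\item[(ii)] There is a measure $\q$ on $(0,T)\times Q\times\R$, finite on $\mathcal K\times\R$ for every compact $\mathcal K\subset(0,T)\times Q$, with
\begin{equation}\label{qlow}
\q\ge\delta_0(\xi-u)\,m|u|^{m-1}\,\ab\nabla u\cdot\nabla u,
\end{equation}
such that for all $s\in[0,T)$ and $\rho\in C_c^2(\R^{d+1})$ the function $\varphi_t=\rho\circ\Psi_{t,s}$ satisfies
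\begin{equation}\label{kin}
\frac d{dt}\int f\varphi_t\,dx\,d\xi=-\D_t(\varphi_t)-\int\partial_\xi\varphi_t\,\q(t,dx,d\xi).
\end{equation}
The identity is meant in distributions, on every open subinterval of $(s,T)$ on which $\varphi_t$ is supported in $Q\times\R$.
\end{itemize}
\end{definition}

The solutions of \cite{FG19,Cli23} satisfy this definition, with $\q$ the sum of the entropy and parabolic defect measures, and with $Q=\R^d$ in the periodic case. Those papers use $\chi=f-\mathbf 1_{\{\xi<0\}}$ in place of $f$. This makes no difference, because their assumption $\nabla_x\cdot A(x,0)=0$ makes $\{\xi<0\}$ invariant under $\Psi_{t,s}$. They also exclude a null set of starting times, which can be restored through the identity $\Psi_{t,s}=\Psi_{s',s}\circ\Psi_{t,s'}$.

\begin{lemma}\label{lem:supp}
Let $U\subset(0,T)\times Q$ be open. If $u\le k$ a.e.\ in $U$, then $\q(U\times(k,\infty))=0$. If $u\ge k$ a.e.\ in $U$, then $\q(U\times(-\infty,k))=0$.
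\end{lemma}

\begin{proof}
Let $\rho\in C_c^\infty(U\times(k,\infty))$, and let $\vartheta_i$ be a smooth partition of unity in time with $\vartheta_i$ supported in $(t_i,t_i+\Delta)$. For small $\Delta$, the functions $\vartheta_i(t)\rho(t_i,\Psi_{t,t_i})$ are supported in a fixed compact subset of $U\times(k,\infty)$. Only the last term of \eqref{kin} is present there. We sum over $i$ and let $\Delta\to0$. Lemma \ref{lem:flow} gives $\int\partial_\xi\rho\,d\q=0$. Thus $\q$ is invariant under upward translations in $U\times(k,\infty)$, and by its finiteness it vanishes there. The second statement is proved in the same way, because $\int\varphi_t\,dx\,d\xi$ is constant in time.
\end{proof}

We next rescale. Fix $0<h<t_0\le T$, a radius $r>0$, a continuous curve $X$ on $[t_0-h,t_0]$ with $\bar B_r(X_t)\subset Q$, and numbers $\xi_1$ and $\omega\ne0$. Set
\begin{equation}\label{scale}
t=t_0+h\tau,\quad x=X_t+ry,\quad\xi=\xi_1+\omega\eta,\qquad w=\frac{u-\xi_1}{\omega},\qquad\kappa(\eta)=\frac{h}{r^2}\,m|\xi_1+\omega\eta|^{m-1}.
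\end{equation}
For $s=t_0+h\sigma\le t$, the rescaled characteristics are
\[
\hat\Psi_{\tau,\sigma}(y,\eta)=(\hat Y,\hat\Pi):=\Big(\frac{Y_{t,s}(x,\xi)-X_s}{r},\ \frac{\Pi_{t,s}(x,\xi)-\xi_1}{\omega}\Big).
\]
They again preserve the Lebesgue measure. Let $\hat\q$ be $r^{-d}\omega^{-2}$ times the image of $\q$, and put $\Cyl_\varrho=(-\varrho,0)\times B_\varrho$. Then \eqref{qlow} and \eqref{kin} hold in $\Cyl_1$ for $w$, $\hat\q$ and $\hat\Psi$, with $\kappa$ in place of $m|\xi|^{m-1}$. We denote the rescaled diffusion term by $\hat\D_\tau$. No derivative of $X$ appears, since $\rho\circ\hat\Psi_{\tau,\sigma}$ is the composition of $\Psi_{t,s}$ with a function independent of $t$. For $\omega<0$ one also uses that $\int\varphi_t\,dx\,d\xi$ is constant.

\begin{definition}\label{def:norm}
Let $\lambda\in(0,1)$ and $0<\varepsilon\le\frac1{100}$. The rescaled solution $w$ is \emph{$(\lambda,\varepsilon)$-normalized} if the following hold.
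\begin{itemize}
\item[(a)] $w\le1$ a.e.\ in $\Cyl_1$.
\item[(b)] For $-1\le\sigma\le\tau\le0$, on $\bar B_1\times[-1,2]$,
\begin{gather*}
|\hat Y-y|+|\partial_\eta\hat Y|\le\tfrac1{100}|\tau-\sigma|^\alpha,\\
|D_y\hat Y-\mathrm I|+|D_y^2\hat Y|+|\hat\Pi-\eta|+|\partial_\eta\hat\Pi-1|+|\nabla_y\hat\Pi|+|D_y^2\hat\Pi|\le\varepsilon|\tau-\sigma|^\alpha.
\end{gather*}
\item[(c)] $\lambda\le\kappa\le\lambda^{-1}$ on $[0,\frac38]$. Moreover $\kappa\le\lambda^{-1}$ on $[0,1]$ if $m\ge1$, and $\int_0^1\kappa\le\lambda^{-1}$ if $m<1$.
\end{itemize}
It is \emph{nondegenerate} if, in addition, $\lambda\le\kappa\le\lambda^{-1}$ on $[0,1]$.
\end{definition}

Three observations will be used repeatedly. First, by (a) and Lemma \ref{lem:supp}, only the values of a test function on $\{\eta\le1\}$ enter the rescaled equation.

Second, every $\rho\in C_c^2(B_{9/10}\times(0,\frac32))$ may be used in it. Indeed, by (b) and Brouwer's theorem, the image of $B_1\times(-1,2)$ under the bijection $\hat\Psi_{\tau,\sigma}$ contains the support of $\rho$. Hence $\rho\circ\hat\Psi_{\tau,\sigma}$ is supported in this box.

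Third, if $w$ is $(\lambda,\varepsilon)$-normalized and nondegenerate and $100\varepsilon\le H\le1$, then its top layer
\begin{equation}\label{zoom}
(w-1+H)/H\quad\text{is $(\lambda,\varepsilon/H)$-normalized and nondegenerate.}
\end{equation}

\section{Continuity of pathwise kinetic solutions}\label{sec:cont}

We first explain the choice of test functions in the case $A=A(\xi)$, where $\Psi_{t,s}(x,\xi)=(x+A'(\xi)z_{s,t},\xi)$. The classical energy inequality comes from $\rho=(\xi-k)_+\phi(x)^2$, with a cutoff $\phi$. After transport,
\[
\partial_\xi\varphi_t=\mathbf 1_{\{\xi>k\}}\phi^2+2(\xi-k)_+\phi\,\nabla\phi\cdot A''(\xi)z_{s,t}.
\]
The second term has no sign, it is integrated against $\q$, and it exceeds the first where $\phi$ is small. We take instead $\rho=(\xi-\psi(x))_+^3$, with $\psi$ larger than $\sup u$ outside a ball. Then
\[
\partial_\xi\varphi_t=3(\xi-\psi)_+^2\big(1-\nabla\psi\cdot A''(\xi)z_{s,t}\big),
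\]
which has the right sign as long as $|\nabla\psi||A''||z_{s,t}|<1$. Restarting the characteristics often enough makes this true for a barrier $\psi$ of any steepness.

The consequences of this computation are Propositions \ref{prop:mass} and \ref{prop:growth}, which are proved at the end of the section. We first derive the theorem from them.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:path}}]
\hfill

\noindent\textbf{Step 0: Set up.}
Let $M\ge1$ be a bound for $|u|$, let $\mathcal K\subset(0,T]\times Q$ be compact, and let $(t_0,x_0)\in\mathcal K$. Put $K=2L$ and $\gamma=\frac1{10(m+1)}$. A scale $h$ is \emph{good} if $Z(t_0,h)\le K$.

We fix $N\ge1$ and a reference level $\xi_0$, to be chosen in Steps 4 and 5, and define
\[
X_t=x_0+\partial_\xi A(x_0,\xi_0)z_{t,t_0},\qquad\mathcal Q(h,r)=\{(t,x):t_0-h<t<t_0,\ |x-X_t|<r\}.
\]
For a closed interval $J\subset[-M-1,M+1]$, let $\mu_J=\max_J|\xi|$, and let $3J$ be the concentric interval of three times the length. We call $J$ \emph{admissible} if
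\begin{equation}\label{adm}
|\partial_\xi A(x,\xi)-\partial_\xi A(x,\xi_0)|+|J|\,|\partial_\xi^2A(x,\xi)|\le N\mu_J^{\frac{m-1}2}\qquad\text{for }x\in\R^d,\ \xi\in3J.
\end{equation}
The radius associated with $h$ and $J$ is $r(h,J)=200NK\big(h\mu_J^{m-1}\big)^{1/2}$. Steps 1 and 2 prove the following.

\smallskip
\emph{Claim.} There are $\theta,\varrho\in(0,1)$, depending only on $d,m,\alpha,\Lambda$ and $NK$, and $h_0>0$, independent of $(t_0,x_0)\in\mathcal K$, $\xi_0$ and $J$, with this property. Let $h\le h_0$ be good, let $J$ be admissible with $|J|\ge h^\gamma$, and put $r=r(h,J)$. If $u\in J$ a.e.\ in $\mathcal Q(h,r)$, then $u\in J'$ a.e.\ in $\mathcal Q(\varrho h,\varrho r)$, for a closed interval $J'\subset J$ with $|J'|=(1-\theta)|J|$.
\smallskip

In this proof, $c$ and $C$ may depend on $m,M,N,K,A$ and on the rough path norm of $z$.

\medskip
\noindent\textbf{Step 1: Normalization.}
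Write $\mu=\mu_J$. Since $\frac12h^\gamma\le\mu\le M+1$ and $\gamma|m-1|\le\frac1{10}$,
\begin{equation}\label{rbound}
c\,h^{11/20}\le r\le C\,h^{9/20}.
\end{equation}
Also $|X_t-x_0|\le C|t-t_0|^\alpha$. So the closure of $\mathcal Q(h,r)$ lies in $(0,T]\times Q$ when $h_0$ is small.

We apply \eqref{scale}, choosing $\xi_1$ and $\omega$ so that $\eta\mapsto\xi_1+\omega\eta$ maps $[0,1]$ onto $J$ and $|\xi_1+\omega|=\mu$. Call the rescaled solution $v$. Then $0\le v\le1$ in $\Cyl_1$, and $\eta\in[-1,2]$ corresponds to $\xi\in3J$. With $\varsigma=|J|/\mu\in(0,2]$,
\[
\kappa(\eta)=\frac m{(200NK)^2}\,\big|1-\varsigma(1-\eta)\big|^{m-1}.
\]
The quantity inside the absolute value lies in $[\frac14,1]$ for $\eta\in[\frac58,1]$, and in $[-1,1]$ for $\eta\in[0,1]$. If $m<1$, then $\int_0^1|1-\varsigma(1-\eta)|^{m-1}d\eta\le4/m$. Hence there is $\lambda=\lambda(m,NK)$ such that $1-v$ satisfies Definition \ref{def:norm}(c), and the diffusivity of $4v-3$ lies in $[\lambda,\lambda^{-1}]$ on $[0,1]$.

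We turn to condition (b). By Lemma \ref{lem:flow},
\begin{align*}
r(\hat Y-y)&=\big(\partial_\xi A(x,\xi)-\partial_\xi A(x_0,\xi_0)\big)z_{s,t}+O(|t-s|^{2\alpha}),\\
r\,\partial_\eta\hat Y&=\omega\,\partial_\xi^2A(x,\xi)z_{s,t}+O(|t-s|^{2\alpha}).
\end{align*}
As $h$ is good, $|z_{s,t}|\le K\sqrt h\,|\tau-\sigma|^\alpha$. For $|y|\le1$ we have $|x-x_0|\le r+Ch^\alpha$. Together with \eqref{adm}, this gives
\[
|\hat Y-y|+|\partial_\eta\hat Y|\le\Big(\frac1{200}+Ch^\alpha+C\frac{h^{2\alpha}}r\Big)|\tau-\sigma|^\alpha.
\]
By the first estimate of Lemma \ref{lem:flow}, the six terms in the second line of (b) are at most $Ch^\alpha(1+|J|^{-1})|\tau-\sigma|^\alpha$. Now $h^{2\alpha}/r\le Ch^{1/10}$ by \eqref{rbound} and $\alpha>\frac13$, and $h^\alpha/|J|\le h^{1/10}$. Therefore, for any prescribed $\varepsilon$ and small $h_0$, both $1-v$ and $4v-3$ are $(\lambda,\varepsilon)$-normalized, and $4v-3$ is nondegenerate.

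\medskip
\noindent\textbf{Step 2: Reduction of the oscillation.}
Let $\nu=\nu(\frac12)$ be the constant of Proposition \ref{prop:mass}. Take $\varepsilon$ from Proposition \ref{prop:growth} for this $\nu$.

If $|\{v<\frac78\}\cap\Cyl_{1/2}|\le\nu$, then Proposition \ref{prop:mass}, applied to $1-v$, gives $v\ge\frac34$ in $\Cyl_{1/4}$. Otherwise $w=4v-3$ satisfies $|\{w\le\frac12\}\cap\Cyl_{1/2}|\ge\nu$. Proposition \ref{prop:growth} then bounds $v$ away from $1$ in a smaller cylinder. This proves the Claim. After decreasing $\theta$ we may assume that $1-\theta\ge2^{-\gamma}$, and so $\theta<\frac14$.

\medskip
\noindent\textbf{Step 3: Iteration along good scales.}
By \eqref{hyp:z} there is $k_0$, independent of $t_0$, such that for $k\ge k_0$ at least half of the scales $2^{-1},\dots,2^{-k}$ are good. Fix an integer $p\ge1$ with $2^{-p}\le\varrho^2/2$, and an integer $j_0\ge k_0$ with $2^{-j_0}\le h_0$. Let $j_1$ be the first good index after $j_0$, and let $j_{i+1}$ be the first good index with $j_{i+1}\ge j_i+p$. There are at most $j_0+pi$ good indices up to $j_i$. Consequently
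\begin{equation}\label{ji}
j_0+i\le j_i\le2j_0+2pi.
\end{equation}
Put $h_i=2^{-j_i}$. Suppose that $|J_1|\ge2^{-\gamma j_0}$ and that $u\in J_1$ a.e.\ in $\mathcal Q(h_1,r(h_1,J_1))$. As long as the intervals are admissible, the Claim produces nested intervals $J_i$ with
\[
|J_i|=(1-\theta)^{i-1}|J_1|\ge h_i^\gamma,\qquad u\in J_i\ \text{ a.e.\ in }\mathcal Q(h_i,r(h_i,J_i)).
\]
To justify the induction, note that $\mu_{J_i}\ge\mu_{J_{i+1}}\ge\mu_{J_i}-\theta|J_i|\ge\frac12\mu_{J_i}$. Hence
\[
r(h_{i+1},J_{i+1})\le(2h_{i+1}/h_i)^{1/2}\,r(h_i,J_i)\le\varrho\,r(h_i,J_i),
\]
and each cylinder lies in the one provided by the previous step.

Let $P_\ell=(t_0-\ell^3,t_0)\times B_\ell(x_0)$. On $P_{h_i}$ we have $|x-X_t|\le Ch_i$. By \eqref{rbound}, $P_{h_i}\subset\mathcal Q(h_i,r(h_i,J_i))$ when $j_0$ is large. In view of \eqref{ji},
\begin{equation}\label{osc}
\essosc_{P_{\ell_i}}u\le(1-\theta)^{i-1}|J_1|,\qquad\ell_i:=2^{-2j_0-2pi},
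\end{equation}
provided that $J_1,\dots,J_{i-1}$ are admissible.

\medskip
\noindent\textbf{Step 4: Continuity.}
Let $\omega_0>0$, and take $\xi_0=0$ and $J_1=[-M,M]$. If $J\subset J_1$ and $|J|\ge\omega_0$, then $\mu_J\in[\omega_0/2,M]$. So there is $N=N(\omega_0,M,m,A)$ for which all these intervals are admissible. We run Step 3 until $|J_i|<\omega_0$. This gives $\ell>0$, independent of $(t_0,x_0)\in\mathcal K$, with $\essosc_{P_\ell}u\le\omega_0$.

Since $\omega_0$ is arbitrary, the averages of $u$ over $P_\ell$ converge as $\ell\to0$, at every point of $(0,T]\times Q$. If $t_0-\ell^3<t\le t_0$ and $|x-x_0|<\ell$, then all small cylinders attached to $(t,x)$ lie in $P_\ell$. So the limits at $(t,x)$ and at $(t_0,x_0)$ differ by at most $\essosc_{P_\ell}u$. The limit is thus a continuous representative of $u$.

\medskip
\noindent\textbf{Step 5: H\"older continuity.}
Assume \eqref{hyp:H}. Take $\xi_0=u(t_0,x_0)$, and let $J_1$ be the interval of length $(M+1)^{-1}$ centred at $\xi_0$. By Step 4, the starting hypothesis of Step 3 holds for large $j_0$, uniformly on $\mathcal K$. By continuity, $\xi_0\in J_i$ for every $i$.

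If $\xi_0\in J\subset J_1$, the left side of \eqref{adm} is at most $3N_A|J|(3\mu_J)^{(m-3)_+/2}$. We distinguish three cases:
\begin{itemize}
\item for $m\ge3$, we use $|J|\le2\mu_J$;
\item for $1\le m<3$, we use $|J|\le\min\{1,2\mu_J\}\le2\mu_J^{(m-1)/2}$;
\item for $m<1$, we use $|J|\le(M+1)^{-1}\le\mu_J^{(m-1)/2}$.
\end{itemize}
In each case $J$ is admissible with $N=1+6\cdot3^mN_A$. Hence \eqref{osc} holds for all $i$, and $\theta$ and $p$ depend only on $d,m,\alpha,\Lambda,N_A,L$. Define $\beta>0$ by $1-\theta=2^{-6p\beta}$. Then $\essosc_{P_\ell}u\le C\ell^{3\beta}$ for small $\ell$, uniformly on $\mathcal K$. It follows that $u$ is locally $\beta$-H\"older continuous.
\end{proof}

It remains to prove the results on normalized solutions. From now on in this section, constants depend only on $d,\alpha,\Lambda,\lambda$, unless we indicate otherwise. We begin with the energy inequality.

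\begin{lemma}\label{lem:energy}
Let $w$ be $(\lambda,\frac1{100})$-normalized. Let $\frac18\le k<l\le\frac14$ and $0<\varrho<\varrho'\le\frac9{10}$, and put $\delta=\min\{l-k,\varrho'-\varrho\}$. Then
\[
\esssup_{-\varrho<\tau<0}\int_{B_\varrho}(w-l)_+\,dy+\hat\q\big(\Cyl_\varrho\times(l,\infty)\big)\le C\delta^{-6}\,\big|\{w>k\}\cap\Cyl_{\varrho'}\big|.
\]
\end{lemma}

\begin{proof}
Choose a smooth $\psi:\R^d\to[k+\frac\delta3,2]$ which equals $k+\frac\delta3$ on $B_{\varrho+\delta/3}$ and $2$ outside $B_{\varrho+2\delta/3}$, with $|\nabla\psi|\le C\delta^{-1}$ and $|D^2\psi|\le C\delta^{-2}$. Let $\rho=(\eta-\psi(y))_+^3$ for $\eta\le\frac54$, cut off smoothly before $\eta=\frac32$.

Let $\Delta=c\,\delta^{1/\alpha}$ with $c$ small, and consider a window $(\sigma,\sigma+2\Delta)\subset(-\varrho',0)$. On it, Definition \ref{def:norm}(b) gives
\[
|\hat Y-y|+|\hat\Pi-\eta|\le\frac\delta6,\qquad\partial_\eta\hat\Pi-\nabla\psi(\hat Y)\cdot\partial_\eta\hat Y\ge\frac12.
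\]
For $\eta\le1$ the transported function is $\varphi=\Theta^3$, where $\Theta=(\hat\Pi-\psi(\hat Y))_+$. It vanishes unless $\eta>k$ and $y\in B_{\varrho'}$, and
\[
\partial_\eta\varphi\ge\tfrac32\Theta^2,\qquad|\nabla_y\varphi|\le C\delta^{-1}\Theta^2,\qquad|\Delta_y\varphi|\le C\delta^{-2},\qquad\Theta\ge\tfrac\delta2\ \text{ on }B_\varrho\times(l,1].
\]
Put $V(\tau)=|\{w(\tau)>k\}\cap B_{\varrho'}|$, so that $E(\tau):=\int\mathbf 1_{\{\eta<w\}}\varphi\,dy\,d\eta\le CV(\tau)$. If $m\ge1$, Young's inequality gives
\[
|\hat\D_\tau(\varphi)|\le\frac1{2\Lambda}\int\Theta^2|_{\eta=w}\,\kappa(w)|\nabla w|^2\,dy+C\delta^{-2}V(\tau).
\]
By \eqref{qlow}, the first term is absorbed by the dissipation. If $m<1$, the second form in \eqref{D} and the bound on $\int_0^1\kappa$ give $|\hat\D_\tau(\varphi)|\le C\delta^{-2}V(\tau)$ directly.

We multiply \eqref{kin} by $\min\{(\tau-\sigma)/\Delta,1\}$ and integrate in time. With $I=(\sigma+\Delta,\sigma+2\Delta)$, the result is
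\[
\esssup_IE+\int_{I\times B_1\times\R}\Theta^2\,d\hat\q\le C\big(\Delta^{-1}+\delta^{-2}\big)\int_\sigma^{\sigma+2\Delta}V\,d\tau\le C\delta^{-3}\int_\sigma^{\sigma+2\Delta}V\,d\tau.
\]
Since $2\Delta\le\delta$, the interval $(-\varrho,0)$ is covered by such intervals $I$, with windows in $(-\varrho',0)$ of bounded overlap. We sum over them and use the lower bound on $\Theta$.
\end{proof}

\begin{proposition}\label{prop:mass}
For every $\varrho\in(0,\frac12]$ there is $\nu(\varrho)>0$ with the following property. If $w$ is $(\lambda,\frac1{100})$-normalized and $|\{w>\frac18\}\cap\Cyl_\varrho|\le\nu(\varrho)$, then $w\le\frac14$ a.e.\ in $\Cyl_{\varrho/2}$.
\end{proposition}

\begin{proof}
Let $k_j=\frac14-2^{-j-3}$, $l_j=\frac12(k_j+k_{j+1})$ and $\varrho_j=\frac\varrho2(1+2^{-j})$. Put
\[
V_j=|\{w>k_j\}\cap\Cyl_{\varrho_j}|,\qquad F_j=\min\{(w-l_j)_+,\tfrac18\}.
\]
The function $F_j$ varies only where $w\in[\frac18,\frac38]$, and there $\lambda\le\kappa\le\lambda^{-1}$. By Lemma \ref{lem:energy} and \eqref{qlow},
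\[
\esssup_{-\varrho_{j+1}<\tau<0}\int_{B_{\varrho_{j+1}}}F_j^2+\int_{\Cyl_{\varrho_{j+1}}}\big(|\nabla F_j|^2+F_j^2\big)\le C(\varrho)\,2^{6j}V_j.
\]
Since $F_j\ge2^{-j-5}$ on $\{w>k_{j+1}\}$, inequality \eqref{sob} yields $V_{j+1}\le C(\varrho)b^jV_j^{1+2/d}$ with $b=b(d)$. We conclude by \eqref{iter}.
\end{proof}

\begin{proposition}\label{prop:growth}
For every $\nu>0$ there are $\theta,\varrho,\varepsilon>0$, depending also on $\nu$, with the following property. If $w$ is $(\lambda,\varepsilon)$-normalized and nondegenerate, and $|\{w\le\frac12\}\cap\Cyl_{1/2}|\ge\nu$, then $w\le1-\theta$ a.e.\ in $\Cyl_\varrho$.
\end{proposition}

\begin{proof}
\hfill

\noindent\textbf{Step 1: The logarithmic estimate.}
This step applies to any nondegenerate $(\lambda,\varepsilon)$-normalized solution and any $\epsilon\in[\varepsilon,\frac1{100}]$. The constants do not depend on $\epsilon$.

Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,\frac58]$ and $\zeta=1$ on $[\frac34,\infty)$. Define
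\[
g(\eta)=\frac{\zeta(\eta)}{1+2\epsilon-\eta}\qquad\text{for }\eta\le1+\epsilon,
\]
and extend $g$ to a smooth nonnegative function which vanishes for $\eta\ge\frac54$. For $\eta\le1+\epsilon$ we have $g^2\le g'\le C\epsilon^{-2}$.

For $R\in\{\frac12,\frac7{10}\}$, let $\phi$ be a cutoff equal to $1$ on $B_{R+1/20}$ and supported in $B_{R+1/10}$. We transport $\rho=g(\eta)\phi(y)^2$ from the time $\sigma=-\frac12$, so that $\varphi=g(\hat\Pi)\phi(\hat Y)^2$. For $\eta\le1$ we have $\hat\Pi\le1+\epsilon$, and $\varphi$ vanishes outside $S=B_{17/20}\times(\frac12,1]$. Omitting the arguments $\hat\Pi$ and $\hat Y$, we get
\[
\partial_\eta\varphi\ge\tfrac{99}{100}g'\phi^2-Cg\phi\ge\tfrac12g'\phi^2-C\mathbf 1_S,\qquad|\nabla_y\varphi|\le\varepsilon g'\phi^2+Cg\phi\le C\sqrt{g'}\,\phi.
\]
Lemma \ref{lem:energy} gives $\hat\q((-\frac12,0)\times S)\le C$. By nondegeneracy we may use the first form in \eqref{D}, and we absorb it with Young's inequality and \eqref{qlow}. With $E(\tau)=\int\mathbf 1_{\{\eta<w\}}\varphi\,dy\,d\eta$, we obtain for a.e.\ $-\frac12<\tau_1<\tau_2<0$
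\begin{equation}\label{log}
E(\tau_2)+c\int_{\tau_1}^{\tau_2}\!\!\int_{B_R}g'(\hat\Pi)|_{\eta=w}\,|\nabla w|^2\,dy\,d\tau\le E(\tau_1)+C.
\end{equation}
We also record that
\begin{equation}\label{gb}
g(\hat\Pi)\le\frac1{1+\epsilon-\eta}\ \text{ for }\eta\le1,\qquad g(\hat\Pi)\ge\frac1{1+3\epsilon-\eta}\ \text{ for }\tfrac45\le\eta\le1.
\end{equation}

\medskip
\noindent\textbf{Step 2: Propagation in time.}
Put $\varrho_1=\nu/(2|B_1|)$. By hypothesis, there is a set of times $\tau_1\in(-\frac12,-\varrho_1)$ of positive measure at which $|\{w(\tau_1)\le\frac12\}\cap B_{1/2}|\ge\nu$. Take $R=\frac12$, and consider the deficit
\[
G(\tau)=\int\mathbf 1_{\{w\le\eta<1\}}\varphi\,dy\,d\eta=\int\mathbf 1_{\{\eta<1\}}\varphi\,dy\,d\eta-E(\tau).
\]
The characteristics preserve the Lebesgue measure, so $\int\mathbf 1_{\{\hat\Pi<1\}}\varphi$ is constant in time. It differs from $\int\mathbf 1_{\{\eta<1\}}\varphi$ by at most $\int_{|\eta-1|\le\varepsilon}\rho\le2|B_1|\varepsilon/\epsilon\le C$. Hence \eqref{log} gives $G(\tau)\ge G(\tau_1)-C$ for a.e.\ $\tau\in(-\varrho_1,0)$.

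On the other hand, \eqref{gb} shows that
\[
G(\tau_1)\ge\nu\Big(\log\frac1\epsilon-3\Big),\qquad G(\tau)\le|B_1|\log2+\big|\{w(\tau)\le1-\epsilon\}\cap B_{7/10}\big|\log\frac2\epsilon.
\]
We can therefore fix $\epsilon=\epsilon_1(\nu)$ so small that, if $\varepsilon\le\epsilon_1$,
\begin{equation}\label{slice}
\big|\{w(\tau)\le1-\epsilon_1\}\cap B_{7/10}\big|\ge\nu/2\qquad\text{for a.e.\ }\tau\in(-\varrho_1,0).
\end{equation}

\medskip
\noindent\textbf{Step 3: Shrinking of the top level set.}
Let $\epsilon_2\le\frac1{100}$ be chosen below, and assume $\varepsilon\le\epsilon_1\epsilon_2/100$. By \eqref{zoom}, Step 1 applies to $w'=(w-1+2\epsilon_1)/(2\epsilon_1)$, with $\epsilon=\epsilon_2$ and $R=\frac7{10}$. Define
\[
F=\Big(\log\frac{1/5}{1+\epsilon_2-w'}\Big)_+.
\]
Where $F>0$ we have $w'>\frac45$. There $g'\ge g^2$ and \eqref{gb} give $|\nabla F|^2\le9g'(\hat\Pi)|\nabla w'|^2$. Moreover $0\le E\le C\log(1/\epsilon_2)$. So \eqref{log} implies
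\[
\int_{-\varrho_1}^0\int_{B_{7/10}}|\nabla F|^2\le C\log\frac1{\epsilon_2}.
\]
By \eqref{slice}, for a.e.\ $\tau\in(-\varrho_1,0)$ the function $F(\tau)$ vanishes on a subset of $B_{7/10}$ of measure at least $\nu/2$. Poincar\'e's inequality then bounds the integral of $F^2$ by $C(\nu)\log(1/\epsilon_2)$. Since $F\ge\log\frac1{10\epsilon_2}$ on $\{w'>1-\epsilon_2\}$,
\[
\big|\{w'>1-\epsilon_2\}\cap\Cyl_{\varrho_1}\big|\le\frac{C(\nu)}{\log(1/\epsilon_2)}.
\]
Choose $\epsilon_2$ so that the right side is at most the constant $\nu(\varrho_1)$ of Proposition \ref{prop:mass}. By \eqref{zoom}, that proposition applies to $w''=(w'-1+\epsilon_2)/\epsilon_2$ and gives $w''\le\frac14$ in $\Cyl_{\varrho_1/2}$. This is the assertion, with $\theta=\frac32\epsilon_1\epsilon_2$, $\varrho=\varrho_1/2$ and $\varepsilon=\epsilon_1\epsilon_2/100$.
\end{proof}

\section{Boundedness of pathwise kinetic solutions}\label{sec:bdd}

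In this section $Q$ is the torus or a smooth bounded domain. We use the following parts of the definitions in \cite{FG19,Cli23}. The solution lies in $L^\infty(0,T;L^2(Q))$. The power $u^{[(m+1)/2]}$ lies in $L^2(0,T;H^1(Q))$, with zero trace in the Dirichlet case. The measure $\q$ is finite. Finally, the integrated form of \eqref{kin} holds between any two times outside a null set $\mathcal N$, which does not contain $0$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:bdd}}]
By the discussion after Definition \ref{def:sol}, only boundedness has to be proved. By symmetry it suffices to bound $u$ from above. Lemma \ref{lem:flow} provides $h>0$ such that
\[
|\Pi_{t,s}-\xi|+|\nabla_x\Pi_{t,s}|+|\partial_\xi\Pi_{t,s}-1|\le\tfrac12\qquad\text{for }0\le t-s\le h.
\]
We show that if $s\notin\mathcal N$ and $u(s)$ is bounded above, then $u$ is bounded above on $I\times Q$, where $I=(s,\min\{s+h,T\})$. Finitely many repetitions then prove the theorem.

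\medskip
\noindent\textbf{Step 1: Admissible test functions.}
Let $\Theta=\Theta(\xi)$ be smooth, equal to zero for $\xi\le2$ and constant for large $\xi$. We claim that \eqref{kin} holds for $\varphi_t=\Theta(\Pi_{t,s})$, with the first form in \eqref{D}. Note that $\varphi_t(x,u)=0$ where $u\le1$, and that on $\{u>1\}$
\[
m u^{m-1}|\nabla u|\le C\,u^{\frac{m+1}2}\,\big|\nabla u^{[\frac{m+1}2]}\big|\in L^1.
\]
A cutoff at $\xi=R$ produces errors bounded by $C/R$ times the mass of $\q$ and the integral of this function. It can therefore be removed.

In the Dirichlet case we also insert a cutoff $\phi_\beta(x)$, equal to $1$ at distance $\beta$ from $\partial Q$, with $|\nabla\phi_\beta|\le C/\beta$. By \cite[Appendix A]{Cli23}, the space characteristics fix $\partial Q$, and $|\partial_\xi Y_{t,s}|\le C\dist(x,\partial Q)$. The errors are then bounded by a constant times
\[
\q\big(\{\dist(x,\partial Q)<C\beta\}\big)+\int_I\int_{\{\dist(x,\partial Q)<C\beta\}}\frac{|u|^{\frac{m+1}2}}{\dist(x,\partial Q)}\,\big|\nabla u^{[\frac{m+1}2]}\big|.
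\]
By Hardy's inequality and dominated convergence, this tends to zero with $\beta$.

\medskip
\noindent\textbf{Step 2: The iteration.}
Let $K\ge\max\{1,\esssup u(s)\}$ and $k_j=(3-2^{-j})K$. Choose a smooth $\Theta_j$ with $0\le\Theta_j'\le1$, equal to $0$ below $k_j$ and to $2^{-j-2}K$ above $k_{j+1}$. Put
\[
U(t,x)=\Pi_{t,s}(x,u(t,x)),\qquad F_j=\Theta_j(U),\qquad V_j=|\{U>k_j\}\cap(I\times Q)|.
\]
Since $\Theta_j'\le1$ and $\partial_\xi\Pi\le\frac32$, we have $\int_{-\infty}^u\Theta_j(\Pi)\,d\xi\ge\frac13F_j^2$. This integral vanishes at time $s$. Where $\Theta_j'(U)\neq0$ we have $K\le u\le4K$. So \eqref{kin}, \eqref{qlow} and Young's inequality give
\[
\esssup_I\int_QF_j^2+K^{m-1}\int_I\!\int_Q\Theta_j'(U)|\nabla u|^2\le CK^{m-1}V_j.
\]
Also $|\nabla F_j|^2\le C\Theta_j'(U)(1+|\nabla u|^2)$ and $F_j\le K$. By \eqref{sob},
\[
(2^{-j-2}K)^{2+\frac4d}\,V_{j+1}\le C(K^{m-1}V_j)^{\frac2d}K^2V_j,\qquad\text{that is,}\qquad V_{j+1}\le Cb^jK^{\frac{2(m-3)}d}V_j^{1+\frac2d}.
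\]
By \eqref{iter}, $V_j\to0$ as soon as $V_0\le cK^{3-m}$. This holds for large $K$, because $V_0\le K^{-m-1}\|u\|_{L^{m+1}}^{m+1}$. Hence $u\le3K+\frac12$ on $I\times Q$.
\end{proof}

\section{Formation of singularities}\label{sec:ex}

Both examples are viscous shock profiles whose width shrinks to zero at time $T$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:ex}}]
\hfill

\noindent\textbf{Step 0: Set up.}
Write $s=T-t$ and $\ell(s)=\log\log(1/s)$. Define the amplitude by
\[
b=\tfrac12(1+\ell^{-1})\ \text{ in case (i)},\qquad b=\ell^{-\frac1{m-3}}\ \text{ in case (ii)}.
\]
Define the width and the signal by
\[
\delta=\Big(\frac{s\,b^{m-1}}{\ell}\Big)^{1/2},\qquad\dot z_t=(4m+2)\frac{\ell\,\delta}{s\,b}=(4m+2)\,b^{\frac{m-3}2}\Big(\frac\ell s\Big)^{1/2}.
\]
In case (i), $\dot z\le C(\ell/s)^{1/2}$, and the right side decreases in $s$. This gives the stated modulus. In case (ii), $\dot z=(4m+2)s^{-1/2}$. These scalar paths are absolutely continuous, and we use their canonical lifts.

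Let primes on $b$ and $\delta$ denote derivatives in $s$. As $s\to0$ we have $s\delta'/\delta\to\frac12$, while $sb'/b\ge c\,\ell^{-2}/\log(1/s)$. So, for small $T$ and $0<s\le T$,
\begin{equation}\label{excond}
\ell\ge1,\qquad b\le1,\qquad0\le\frac{s\delta'}\delta\le1,\qquad\frac{sb'}b\ge\frac6{(\log(1/s))^4}=6e^{-4\ell}.
\end{equation}

\medskip
\noindent\textbf{Step 1: A subsolution.}
Let $U=\tanh$, $y=x/\delta$ and $\underline u(t,x)=b\,U(y)$. Put $\kappa_\epsilon(\xi)=m(\xi^2+\epsilon)^{(m-1)/2}$, and consider
\begin{equation}\label{exeq}
\partial_tu=\partial_x\big(\kappa_\epsilon(u)\partial_xu\big)+\dot z\,u\,\partial_xu.
\end{equation}
Fix $T'<T$. For small $\epsilon$ we have $\kappa_\epsilon(\underline u)\le2mb^{m-1}$ on $[0,T']$. For $x>0$ we have $\kappa_\epsilon'(\underline u)\ge0$ and $U''=-2UU'\le0$. Therefore
\[
\partial_x\big(\kappa_\epsilon(\underline u)\partial_x\underline u\big)+\dot z\,\underline u\,\partial_x\underline u\ge\big(-4m+(4m+2)\big)\frac{b\ell}sUU'=\frac{2b\ell}sUU'.
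\]
By \eqref{excond}, $\partial_t\underline u\le\frac bs\big(yU'-6e^{-4\ell}U\big)$. Finally, $y/U\le1+y$ and $U'\le4e^{-2y}$, so
\[
U'\Big(\frac yU-2\ell\Big)\le4e^{-2y}(1+y-2\ell)_+\le6e^{-4\ell}.
\]
Hence $\underline u$ is a subsolution of \eqref{exeq} on $[0,T']\times(0,\infty)$.

\medskip
\noindent\textbf{Step 2: The solution.}
Let $u^\epsilon$ be the bounded classical solution of \eqref{exeq} on $[0,T)\times\R$ with initial datum $\underline u(0,\cdot)$; see \cite[Chapter V]{LSU68}. By uniqueness and the maximum principle, it is odd and nondecreasing in $x$, and $|u^\epsilon|\le1$. Comparison on the half-line gives $u^\epsilon\ge\underline u$ on $[0,T']\times(0,\infty)$ for small $\epsilon$.

The monotonicity in $x$ and the equation make $(u^\epsilon)$ precompact in $L^1_{\rm loc}$. Testing \eqref{exeq} with $u^\epsilon\phi(x)^2$ shows that the measures $\delta_0(\xi-u^\epsilon)\kappa_\epsilon(u^\epsilon)|\partial_xu^\epsilon|^2$ are locally bounded. By the chain rule, $u^\epsilon$ satisfies \eqref{kin} with these measures and with the second form in \eqref{D}, where $\kappa_\epsilon$ replaces $m|\xi|^{m-1}$. In this form the identity passes to the limit along a subsequence. Since $\kappa_\epsilon\ge m|\xi|^{m-1}$, weak lower semicontinuity gives Definition \ref{def:sol}(i) and \eqref{qlow}, as in \cite[Section 5]{Cli23}.

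The limit $u$ is thus a local pathwise kinetic solution. It is odd, and
\[
u(t,x)\ge b\tanh1\qquad\text{for a.e.\ }(t,x)\text{ with }x\ge\delta.
\]
Recall that $\delta\le\sqrt s$. In case (i) we have $b\ge\frac12$, so the essential oscillation of $u$ is at least $\tanh1$ in every neighbourhood of $(T,0)$. In case (ii), $u(t,\cdot)$ varies by at least $2\tanh(1)\,(\log\log(1/s))^{-1/(m-3)}$ over an interval of length $2\sqrt s$. This rules out every H\"older bound.
\end{proof}

\appendix
\section{Rough path estimates}\label{sec:app}

The following facts about flows are standard.

\begin{lemma}\label{lem:flow}
Let $W=(\partial_\xi A,-\nabla_x\cdot A)$. The maps $\Psi_{t,s}$ are $C^2$ diffeomorphisms which preserve the Lebesgue measure. For $0\le s\le t\le T$,
\[
\|\Psi_{t,s}-\mathrm{id}\|_{C_b^2}\le C|t-s|^\alpha,\qquad\|\Psi_{t,s}-\mathrm{id}-Wz_{s,t}\|_{C_b^1}\le C|t-s|^{2\alpha},
\]
where $C$ depends on $T$, $\alpha$, $\|W\|_{C^5_b}$ and the rough path norm of $z$.
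\end{lemma}

\begin{proof}
For $C_b^5$ vector fields and $\alpha>\frac13$, the flow, its inverse and their first two derivatives are $\alpha$-H\"older continuous in time, uniformly in space. See \cite[Lemma 13]{CDFO13}, recalled in \cite[Proposition A.1]{Cli23}. As $\Psi_{s,s}=\mathrm{id}$, this is the first estimate.

The pair $(\Psi_{t,s},D\Psi_{t,s})$ solves a rough differential equation driven by the time reversal of $z$, and its second component stays bounded. The second estimate is the first order Euler expansion for this equation \cite[Chapter 10]{FV10}.

The fields $W$ are divergence free in $(x,\xi)$. So the Jacobian equals one for smooth signals, and by approximation for geometric rough paths.
\end{proof}

We end with the count of good scales. It is a version of Krylov's square root law \cite{Kry03} for H\"older seminorms, and we include the short proof.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:BM}}]
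Extending $z$ to a two-sided Brownian motion can only increase $Z$. Fix $k\ge1$ and $t\in2^{-k}\mathbb Z$, and put
\[
\zeta_i=2^{i(\frac12-\alpha)}[z]_{\alpha;[t-2^{-i},\,t-2^{-i-1}]}\quad\text{for }0\le i<k,\qquad\zeta_k=Z(t,2^{-k}).
\]
These variables are independent. By Brownian scaling and Fernique's theorem, $\mathbb E\,e^{\zeta_i}\le c_0$ for a constant $c_0=c_0(n,\alpha)\geq1$. The H\"older seminorm is subadditive over adjacent intervals, so
\[
Z(t,2^{-j})\le\sum_{i=j}^k2^{-(i-j)(\frac12-\alpha)}\zeta_i,\qquad\sum_{j=0}^kZ(t,2^{-j})\le C_\alpha\sum_{i=0}^k\zeta_i.
\]
With $L_0=\log(4c_0)$, Markov's inequality gives $\mathbb P(\sum_i\zeta_i>L_0k)\le c_04^{-k}$. There are at most $(T+2)2^k$ grid points in $[0,T+1]$. By the Borel--Cantelli lemma, almost surely $\sum_{j=0}^kZ(t,2^{-j})\le C_\alpha L_0k$ for all large $k$ and all these points.

For $t'\in[0,T]$, let $t$ be the grid point in $[t',t'+2^{-k})$. If $1\le j\le k$, then $[t'-2^{-j},t']\subset[t-2^{1-j},t]$, and so $Z(t',2^{-j})\le2Z(t,2^{1-j})$. Thus \eqref{hyp:z} holds with $L=2C_\alpha L_0$.
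\end{proof}

\end{document}
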